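\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\len}{\operatorname{len}}

\begin{document}

\title[Quasiregular maps of Carnot groups]{The theorems of Reshetnyak, Rickman and Zorich on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every Carnot group nonconstant quasiregular maps are open and discrete. The same holds for continuous maps whose distortion is integrable to a power greater than $Q-1$, where $Q$ is the homogeneous dimension. We also prove that a nonconstant entire $K$-quasiregular map omits at most $CK^Q$ points, and that in dimension at least three it is a homeomorphism as soon as it is locally injective. The proofs use the translations and the dilations of the group in place of nonlinear potential theory.
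\end{abstract}

\maketitle
\tableofcontents

\section{Overture}

\subsection{Overview of the results}
By a theorem of Reshetnyak \cite{Res}, a nonconstant quasiregular map of $\R^n$ is open and discrete. Heinonen and Holopainen \cite{HH} defined quasiregular maps on Carnot groups and proved the analogous statement on groups of Heisenberg type. Its validity on an arbitrary Carnot group was left open there, and it was still open in \cite{KMX2}.

The main purpose of this paper is to settle that problem. Throughout, $\G$ is a Carnot group of topological dimension $n\geq2$ and homogeneous dimension $Q$, and $\Omega\subseteq\G$ is a domain. The remaining terms are defined in Section~\ref{notation}.

\begin{theorem}\label{main}
Every nonconstant quasiregular map $f:\Omega\to\G$ is open and discrete. More generally, this holds for every nonconstant continuous map with finite distortion $K\in L^r_\loc(\Omega)$, where $r>Q-1$.
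\end{theorem}

On $\R^n$, $n\geq3$, the exponent $r=Q-1$ is not sufficient, see \cite{HR}. Our second result extends the Picard theorem of Rickman \cite{Ric80}.

\begin{theorem}\label{picard}
There is a constant $C$, depending only on $\G$, such that every nonconstant $K$-quasiregular map $f:\G\to\G$ omits at most $CK^Q$ points.
\end{theorem}

The third one extends the global homeomorphism theorem of Zorich \cite{Zor67}. The exponential map of the plane shows that the restriction on $n$ is needed.

\begin{theorem}\label{zorich}
If $n\geq3$, every locally injective quasiregular map $f:\G\to\G$ is a homeomorphism of $\G$ onto itself.
\end{theorem}

Our starting point for Theorem~\ref{zorich} is the method of Le Donne, Ottazzi and Warhurst \cite{LOW}. Given a local quasiconformal map $f$ into a group, they carry the translations of the target back to the source by $f$, and they exploit the fact that the maps so obtained still satisfy the group law. We do this with a map that is only locally invertible, and we show that the transported flows are complete and satisfy the group law almost everywhere. For Theorems~\ref{main} and~\ref{picard} no inverse is available. There we transport vector fields instead of flows. The essential one is the generator of the dilations centered at a point of the target.

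A Carnot group is \emph{ultrarigid} if its only strata preserving automorphisms are the dilations. The rigidity theorem of \cite{LOW} for such groups turns out not to require injectivity or any bound on the distortion.

\begin{corollary}\label{ultra}
If $\G$ is ultrarigid, every nonconstant continuous map $\Omega\to\G$ of finite distortion is the restriction of a dilation followed by a left translation.
\end{corollary}

\subsection{State of the art}
Reshetnyak's proof pulls back the $n$-harmonic function $\log|y|$ and applies potential theory to the result. The work of Heinonen and Holopainen \cite{HH}, Dairbekov \cite{Dai} and Vodopyanov \cite{Vod} on groups of step two follows this plan. Two things are needed to carry it out. The first is that pullback commutes with the exterior derivative on suitable forms of codegree one. Kleiner, M\"uller and Xie \cite{KMX1,KMX2} proved this on all Carnot groups, and deduced that quasiregular maps are H\"older continuous and Pansu differentiable almost everywhere. We rely on their work.

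The second is a sufficiently regular $Q$-harmonic function with a logarithmic singularity. A singular solution exists on every Carnot group \cite{BHT}, but its regularity enters the works above either through an explicit formula or as a hypothesis. For unbounded distortion, Theorem~\ref{main} is due to Villamor and Manfredi \cite{VM} on $\R^n$. Basalaev and Vodopyanov \cite{BV} proved it on groups with a $Q$-harmonic function of the form $\log\rho$, where $\rho$ is a $C^2$ homogeneous norm. These include the groups of Heisenberg type.

We use no $Q$-harmonic function. As in \cite{VM} and in the proof of Onninen and Zhong \cite{OZ}, we reduce Theorem~\ref{main} to an energy estimate for the iterated logarithm of the distance from $f$ to a point. The new step is the way in which this estimate is obtained. We rewrite the generator of the dilations as a horizontal field with the same divergence. This gives a differential inequality for a measure on the real line, Theorem~\ref{flux}.

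For value distribution on groups of Heisenberg type see Markina and Vodopyanov \cite{MV}. Our proof of Theorem~\ref{picard} borrows from Rickman the choice of a doubling ball of large mass, and from Bonk and Poggi-Corradini \cite{BPC} the comparison of an upper and a lower energy bound near the omitted values. On $\R^n$, $n\geq3$, the number of omitted values cannot be bounded independently of $K$, see \cite{DP}.

Zorich treated contact manifolds, and so the Heisenberg groups, in \cite{Zor06}. We know of no earlier proof of Theorem~\ref{zorich} for all Carnot groups. The Euclidean proof lifts spherical caps. We lift horizontal loops instead, and combine the filling of loops by dilation, see \cite{Pit}, with a chaining argument in the manner of Kolmogorov.

\subsection{Structure of the paper}
Section~\ref{notation} contains the notation and the results that we quote. In Section~\ref{open} we state Theorem~\ref{flux} and deduce Theorem~\ref{main}. Section~\ref{omit} proves Theorem~\ref{picard}. In Section~\ref{conj} we transport the translations and prove Theorem~\ref{zorich} and Corollary~\ref{ultra}. The proof of Theorem~\ref{flux} is in Section~\ref{proofflux}, which uses nothing from Sections~\ref{open}--\ref{conj} except that statement.

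\section{Notation and preliminaries}\label{notation}

\subsection{Carnot groups}
Let $\g=V_1\oplus\dots\oplus V_s$ be the stratified Lie algebra of $\G$, so that $Q=\sum_j j\dim V_j\geq2$. We put $Q'=Q/(Q-1)$. The dilations are denoted by $\delta_\lambda$. An orthonormal basis $X_i$ of $V_1$ determines the Carnot--Carath\'eodory distance $d$, the horizontal gradient $\nabla u=(X_iu)$, and the divergence $\dv W=\sum X_iW_i$ of a horizontal field $W=\sum W_iX_i$. Integrals with no indicated measure are taken with respect to a fixed Haar measure, given by a volume form $\vol$. If $B$ is a ball, $\lambda B$ is the concentric ball with $\lambda$ times its radius. Unless otherwise stated, $C$ and $c$ are positive constants that depend only on $\G$.

We fix a homogeneous norm $\|\cdot\|$ that is smooth away from the identity $e$. For $y\in\G$ we set
\[
\ell_y(z)=-\log\|y^{-1}z\|,\qquad \ell_y(y)=+\infty .
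\]
By homogeneity, $|\nabla\ell_y|\leq Ce^{\ell_y}$. The function $\ell_y$ has no local extremum on $\G\setminus\{y\}$, since it is strictly monotone along the curves $\lambda\mapsto y\,\delta_\lambda(z)$.

Carnot groups are Ahlfors $Q$-regular and satisfy a $(1,1)$-Poincar\'e inequality \cite{Jer}. Hence \cite[Theorem 5.9]{HK} gives the following.

\begin{theorem}[J. Heinonen, P. Koskela]\label{loewner}
There is $\Lambda=\Lambda(\G)\geq1$ with this property. Let $Q-1<q\leq Q$, let $B$ be a ball of radius $R$, and let $E,F\subset B$ be continua of diameter at least $aR>0$. If $u\in W^{1,q}(\Lambda B)$ is continuous, $u\geq1$ on $E$ and $u\leq0$ on $F$, then
\[
\int_{\Lambda B}|\nabla u|^q\geq c(\G,q,a)\,R^{Q-q}.
\]
\end{theorem}

\subsection{Maps of finite distortion}
A map $f$ in the horizontal Sobolev class $W^{1,Q}_\loc(\Omega;\G)$ has almost everywhere an approximate Pansu differential $Df$, which is a strata preserving endomorphism of $\g$, see \cite{KMX2}. We write $|Df|$ for its norm on $V_1$ and $J=\det Df$. If $\phi$ is smooth, then $|\nabla(\phi\circ f)|\leq|\nabla\phi|(f)\,|Df|$.

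\begin{definition}
A map $f\in W^{1,Q}_\loc(\Omega;\G)$ has \emph{finite distortion} $K$, where $K:\Omega\to[1,\infty)$ is measurable, if $|Df|^Q\leq KJ$ almost everywhere. It is \emph{$K$-quasiregular} if this holds with a constant $K$.
\end{definition}

A covector dual to $V_j$ has weight $j$, and weights add under the wedge product. The Pansu pullback $f_P^*\omega$ of a form is defined with $Df$ in place of the ordinary differential. It preserves weights. We need the approximation theorem of \cite{KMX1}, in the version for the exponent $Q$ proved in \cite{KMX2}, together with one of its consequences from \cite{KMX2}.

\begin{theorem}[B. Kleiner, S. M\"uller, X. Xie]\label{kmx}
Let $f\in W^{1,Q}_\loc(\Omega;\G)$ be continuous. There are smooth maps $f_\rho$, defined on open sets exhausting $\Omega$ and converging locally uniformly to $f$ as $\rho\to0$, such that
\[
\int f_\rho^*\omega\wedge\alpha\longrightarrow\int f_P^*\omega\wedge\alpha .
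\]
Here $\omega$ and $\alpha$ are any smooth compactly supported forms on $\G$ and $\Omega$, of complementary degrees and of weights at least $w$ and at least $Q-w$, for some $w$.

Moreover, every quasiregular map has a continuous representative, which is Pansu differentiable almost everywhere.
\end{theorem}

We always use the continuous representative.

\begin{lemma}\label{degree}
Let $f\in W^{1,Q}_\loc(\Omega;\G)$ be continuous and let $D\Subset\Omega$ be a domain. If $\phi\in C_c^\infty(\G)$ is supported in the component of $\G\setminus f(\partial D)$ that contains $y$, then
\[
\int_D\phi(f)\,J=\deg(f,D,y)\int\phi .
\]
\end{lemma}

\begin{proof}
For small $\rho$ the formula holds for $f_\rho$ and its Jacobian, with the same degree. The functions $\phi(f_\rho)|_D$ are supported in a fixed compact subset of $D$. Apply Theorem~\ref{kmx} with $\omega=\phi\,\vol$, taking for $\alpha$ a function in $C_c^\infty(D)$ equal to $1$ on that subset.
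\end{proof}

\subsection{Light maps}
A continuous map is \emph{light} if its fibers are totally disconnected. It is \emph{sense-preserving} if $\deg(f,D,y)>0$ for all domains $D\Subset\Omega$ and all $y\in f(D)\setminus f(\partial D)$. Recall that $\G$ is diffeomorphic to $\R^n$.

\begin{theorem}[C. Titus, G. Young, \cite{TY}]\label{ty}
A light sense-preserving map from a domain of $\R^n$ to $\R^n$ is open and discrete.
\end{theorem}

\section{Openness and discreteness}\label{open}

\subsection{The flux inequality}
Let $f:\Omega\to\G$ be continuous and of finite distortion $K$, with $K^{Q-1}\in L^1_\loc$. Given $y\in\G$ and $0\leq\eta\in C_c^\infty(\Omega)$, define a measure $\sigma=\sigma_{y,\eta}$ on $\R$ by
\[
\int\theta\,d\sigma=\int_{\{f\neq y\}}\eta^Q\,\theta(\ell_y\circ f)\,e^{Q\,\ell_y\circ f}\,J .
\]
It is finite on compact intervals. For a function $b$ on $\R$ we put $b^*=\sum_{i=0}^{s-1}|b^{(i)}|$. The following theorem is proved in Section~\ref{proofflux}.

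\begin{theorem}\label{flux}
There is a smooth positive function $\psi$ on $\G$, with $\int\psi=1$, such that the following hold for all $f$, $y$ and $\eta$ as above.
\begin{itemize}
\item[{[\ref{flux}.1]}] For every smooth horizontal field $W$ on $\G$ and every $\chi\in C_c^\infty(\Omega)$,
\[
\Big|\int\chi\,(\dv W)(f)\,J\Big|\leq C\int|\nabla\chi|\,|W(f)|\,|Df|^{Q-1}.
\]
\item[{[\ref{flux}.2]}] For every $b\in C^s(\R)$ with compact support in $(0,\infty)$,
\[
\Big|\int b'\,d\sigma\Big|\leq C\Big(\int(b^*)^{Q'}d\sigma\Big)^{1/Q'}
\Big(\int_{\{\ell_y\circ f>0\}}K^{Q-1}|\nabla\eta|^Q\Big)^{1/Q}.
\]
\item[{[\ref{flux}.3]}] Let $\mu=\psi(f)J\,\vol$. For every $\phi\in C_c^\infty(\G)$ there is $C_\phi$ such that
\[
\Big|\int\eta^Q\phi(f)J-\int\phi\int\eta^Qd\mu\Big|\leq C_\phi\Big(\int\eta^Qd\mu\Big)^{1/Q'}
\Big(\int K^{Q-1}|\nabla\eta|^Q\Big)^{1/Q}.
\]
\end{itemize}
\end{theorem}

To build test functions for [\ref{flux}.2], we fix a smooth nondecreasing function $\zeta$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. We also put
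\[
M=sQ+1,\qquad \tau_T(t)=\max(1-t/T,0)\quad(T\geq2).
\]
Then $\tau_T^M\in C^s$. Since $(M-s+1)Q'\geq M-1$, we have
\begin{equation}\label{tau}
\big((\tau_T^M)^*\big)^{Q'}\leq C\,\tau_T^{M-1}\qquad\text{on }[0,\infty).
\end{equation}

\begin{lemma}\label{hardy}
We have $\int_{[1,\infty)}t^{-Q}\,d\sigma(t)<\infty$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_T$ and take $b(t)=\zeta(t)\,t^{1-Q}\tau(t)^M$. On $[1,T]$,
\[
-b'=(Q-1)t^{-Q}\tau^M+\frac MT\,t^{1-Q}\tau^{M-1}
\geq t^{-Q}\tau^{M-1}\Big(\tau+\frac tT\Big)=t^{-Q}\tau^{M-1}.
\]
On the same interval $(b^*)^{Q'}\leq Ct^{-Q}\tau^{M-1}$, by \eqref{tau} and the Leibniz rule. On $[1/2,1]$ the functions $b'$ and $b^*$ are bounded independently of $T$. Set $I_T=\int_{[1,\infty)}t^{-Q}\tau^{M-1}d\sigma$, which is finite. Then [\ref{flux}.2] gives
\[
I_T\leq C_0+C_0(I_T+C_0)^{1/Q'},
\]
with $C_0$ independent of $T$. As $Q'>1$, the numbers $I_T$ are bounded. Let $T\to\infty$ and use monotone convergence.
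\end{proof}

\subsection{Proof of Theorem~\ref{main}}
It is enough to prove the second assertion. We first show that $f$ is light.

Suppose that a fiber $f^{-1}(y)$ contains a nondegenerate continuum. Let $Z$ be the set of points all of whose neighborhoods contain a nondegenerate subcontinuum of $f^{-1}(y)$. This set is nonempty and closed in $\Omega$. It is contained in the fiber and contains its interior. If $Z$ were contained in that interior, it would be open, and $f$ would be constant. So some point of $Z$ is not interior to the fiber. A small ball $B$ around this point satisfies $\Lambda B\Subset\Omega$ and contains nondegenerate continua $E$ and $F$ with $f=y$ on $E$ and $f\neq y$ on $F$.

Choose $\eta=1$ on $\Lambda B$. For $T\geq2$ let $u_T=\Phi_T(\ell_y\circ f)$, where $\Phi_T(t)$ equals $0$ for $t\leq1$, equals $\log t/\log T$ on $[1,T]$, and equals $1$ for $t\geq T$. This is a continuous Sobolev function. It equals $1$ on $E$, and it is at most $1/2$ on $F$ when $T$ is large. Since $|Df|^Q/K\leq J$, Lemma~\ref{hardy} gives
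\[
\int_{\Lambda B}\frac{|\nabla u_T|^Q}{K}\leq\frac{C}{(\log T)^Q}\int_{[1,\infty)}t^{-Q}d\sigma\longrightarrow0 .
\]
Put $q=Qr/(r+1)$. The condition $r>Q-1$ says that $q>Q-1$. By H\"older's inequality,
\[
\int_{\Lambda B}|\nabla u_T|^q\leq\Big(\int_{\Lambda B}\frac{|\nabla u_T|^Q}{K}\Big)^{q/Q}\Big(\int_{\Lambda B}K^r\Big)^{1-q/Q}\longrightarrow0 .
\]
This contradicts Theorem~\ref{loewner}, applied to $2u_T-1$. Hence $f$ is light.

Now let $D\Subset\Omega$ be a domain and $y\in f(D)\setminus f(\partial D)$. Take $\phi\geq0$ in Lemma~\ref{degree}, with $\phi(y)>0$. If $\int_D\phi(f)J$ vanished, then $J$, and so $Df$, would vanish almost everywhere on the nonempty open set $D\cap\{\phi\circ f>0\}$. Then $f$ would be constant on a ball, which is impossible for a light map. So $f$ is sense-preserving, and Theorem~\ref{ty} applies.\qed

\section{Omitted values}\label{omit}

In this section $f:\G\to\G$ is nonconstant and $K$-quasiregular, and $\mu$ is the measure of [\ref{flux}.3].

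\subsection{Balls of large mass}
Suppose that $f$ omits $y$. By Theorem~\ref{main}, $f$ is open, so $\ell_y\circ f$ has no local extremum. Therefore, for every $t$,
\begin{equation}\label{unbounded}
\text{all components of $\{\ell_y\circ f>t\}$ and $\{\ell_y\circ f<t\}$ are unbounded.}
\end{equation}

\begin{lemma}\label{infinite}
If $f$ is not surjective, then $\mu(\G)=\infty$.
\end{lemma}

\begin{proof}
Take $y\in\partial f(\G)$. As $f(\G)$ is open, $y$ is omitted. Choose $t$ such that $\{\ell_y\circ f<t\}$ is nonempty. The set $\{\ell_y\circ f>t+1\}$ is nonempty too. Let $u$ be the truncation of $\ell_y\circ f-t$ to $[0,1]$.

Assume that $\mu(\G)<\infty$. Since $\psi$ has a positive minimum on the compact set $\{t\leq\ell_y\leq t+1\}$, we get $\int|\nabla u|^Q<\infty$. There are functions $\chi:\G\to[0,1]$ that vanish on an arbitrarily large ball, equal $1$ outside a larger ball, and have $\int|\nabla\chi|^Q$ arbitrarily small: use truncated multiples of $\log\|\cdot\|$. So we can make $\int|\nabla(\chi u)|^Q$ as small as we wish. By \eqref{unbounded}, for all large $R$ each of the sets $\{\chi u=1\}$ and $\{\chi u=0\}$ contains an arc of diameter at least $R$ in $B(e,3R)$. This contradicts Theorem~\ref{loewner}.
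\end{proof}

The next statement is a form of Rickman's hunting lemma, see \cite{BPC}.

\begin{lemma}\label{hunt}
If $\mu(\G)=\infty$, there are balls $B$ with $\mu(B)$ arbitrarily large and $\mu(6\Lambda B)\leq D\mu(B)$, where $D$ depends only on $\G$.
\end{lemma}

\begin{proof}
Choose $D$ so that $6\Lambda B$ can always be covered by $D$ balls centered in it, of half the radius of $B$. If the inequality fails for $B$, one of these balls has greater measure than $B$. Start from a ball of large measure and repeat. If the process never stopped, the balls would converge to an atom of $\mu$, and $\mu$ has none.
\end{proof}

\subsection{Proof of Theorem~\ref{picard}}
Suppose that $f$ omits distinct points $y_1,\dots,y_k$, with $k\geq3$, and write $\ell_j=\ell_{y_j}$. After composing $f$ with a dilation, which does not change $K$, we may assume that the sets $\{\ell_j>0\}$ are pairwise disjoint.

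Take a ball $B$ given by Lemmas~\ref{infinite} and~\ref{hunt}, and put $A=\mu(B)$. We are free to take $A$ large in terms of $K$ and of the points $y_j$. By translating and dilating fixed functions, we find smooth $\eta_1,\eta_2:\G\to[0,1]$ with $\int|\nabla\eta_i|^Q\leq C$ and
\[
\eta_1=1\text{ on }B,\quad\spt\eta_1\subset2B,\qquad
\eta_2=1\text{ on }3\Lambda B,\quad\spt\eta_2\subset6\Lambda B .
\]
Thus $A\leq\int\eta_i^Qd\mu\leq DA$. The sets $\{\ell_j\circ f>0\}$ are disjoint, so for at least two indices, say $j=1,2$,
\begin{equation}\label{good}
\int_{\{\ell_j\circ f>0\}}\big(|\nabla\eta_1|^Q+|\nabla\eta_2|^Q\big)\leq\frac Ck .
\end{equation}
Let $\sigma$ be any of the four measures $\sigma_{y_j,\eta_i}$, $i,j\in\{1,2\}$.

For $\theta\in C_c^\infty(\R)$, integration in polar coordinates gives $\int\theta(\ell_j)e^{Q\ell_j}=\kappa\int_\R\theta$, where $\kappa>0$ depends only on $\G$. We apply [\ref{flux}.3] to $\phi=\theta(\ell_j)e^{Q\ell_j}$, first with $\theta=\zeta'$ and then with a fixed $\theta\geq0$ that is at least $1$ on $[0,1]$. The error terms are $O(A^{1/Q'})$ as $A\to\infty$. So for large $A$,
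\begin{equation}\label{base}
\int\zeta'\,d\sigma\geq\frac\kappa2A,\qquad\sigma([0,1])\leq CA .
\end{equation}

Let $\varepsilon\in(0,1]$, to be chosen in terms of $\G$ alone. Define $L$ by
\begin{equation}\label{L}
L^{Q-1}=\varepsilon AkK^{1-Q}.
\end{equation}
We take $A$ so large that $L\geq1$. By \eqref{good}, the last factor in [\ref{flux}.2] is at most
\begin{equation}\label{factor}
C\big(K^{Q-1}/k\big)^{1/Q}=C\varepsilon^{1/Q}A^{1/Q}L^{-1/Q'}.
\end{equation}

We first claim that
\begin{equation}\label{upper}
\sigma([0,L])\leq CAL,
\end{equation}
with $C$ independent of $\varepsilon$. Write $\tau=\tau_{2L}$, take $b=\zeta\tau^M$, and put $I=\int_{[1,\infty)}\tau^{M-1}d\sigma$. For $t\geq0$ we have $b'=\zeta'\tau^M-\frac M{2L}\zeta\tau^{M-1}$. Hence [\ref{flux}.2], \eqref{tau}, \eqref{base} and \eqref{factor} give
\[
\frac IL\leq CA+C(I+A)^{1/Q'}A^{1/Q}L^{-1/Q'}.
\]
So $x=I/(AL)$ satisfies $x\leq C+C(x+1)^{1/Q'}$, whence $x\leq C$. Since $\tau\geq1/2$ on $[1,L]$, the claim follows.

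Next we claim that, if $\varepsilon$ is small, both $\ell_1\circ f$ and $\ell_2\circ f$ exceed $L$ somewhere in $2B$. Otherwise $\sigma=\sigma_{y_j,\eta_1}$ is supported in $(-\infty,L]$ for $j=1$ or $j=2$. Apply [\ref{flux}.2] to a compactly supported smooth $b$ that agrees with $\zeta$ on $(-\infty,L]$. By \eqref{base}, \eqref{factor} and \eqref{upper},
\[
\frac\kappa2A\leq C(AL)^{1/Q'}\varepsilon^{1/Q}A^{1/Q}L^{-1/Q'}=C\varepsilon^{1/Q}A .
\]
This is false for a small $\varepsilon=\varepsilon(\G)$, which we now fix.

By \eqref{unbounded}, each of the sets $\{\ell_j\circ f>L\}$, $j=1,2$, contains an arc in $3B$ whose diameter is at least half the radius of $B$. Let $u$ be the truncation of $(\ell_1\circ f)/L$ to $[0,1]$. It equals $1$ on the first arc and $0$ on the second. Theorem~\ref{loewner}, \eqref{upper} and \eqref{L} yield
\[
c\leq\int_{3\Lambda B}|\nabla u|^Q\leq\frac{CK}{L^Q}\,\sigma_{y_1,\eta_2}([0,L])\leq\frac{CKA}{L^{Q-1}}=\frac{CK^Q}{\varepsilon k}.
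\]
Therefore $k\leq CK^Q$.\qed

\section{Transporting the translations}\label{conj}

Until Section~\ref{ultraproof} we assume that $n\geq3$ and that $f:\G\to\G$ is $K$-quasiregular and locally injective, hence a local homeomorphism. The assumption on $n$ is used only through the inequality
\begin{equation}\label{Qs}
Q>s+1 .
\end{equation}
It is clear for $s=1$. For $s\geq2$ it follows from $Q\geq1+s(s+1)/2$.

\subsection{Lifting words}
Let $m=J\,\vol$. By Lemma~\ref{degree}, on a small ball where $f$ is injective, $f$ maps $m$ to Haar measure. In particular nonempty open sets have positive $m$-measure.

A \emph{word} is a finite sequence $w=(Y_1,\dots,Y_k)$ of vectors of $V_1$. Its length is $\len w=\sum|Y_i|$ and its value is $[w]=\exp Y_1\cdots\exp Y_k$. It is \emph{closed} if $[w]=e$. A word describes a horizontal path from $e$ to $[w]$, made of segments of one parameter subgroups. By \cite[Lemma 1.40]{FS},
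\begin{equation}\label{FS}
\text{every $z\in\G$ is the value of a word of length at most $Cd(e,z)$.}
\end{equation}

Given a point $p$ of the source, left translate the path of $w$ so that it starts at $f(p)$. If this path has a lift starting at $p$, we denote the endpoint of the lift by $p\cdot w$. The map $p\mapsto p\cdot w$ has an open domain. It is injective, because the reversed word $w^{-1}$ undoes it. Locally it is the right translation by $[w]$ conjugated by $f$. So it preserves $m$, since $\G$ is unimodular.

Fix a smooth function $u$ on $\G$ that equals $\log\log\|p\|$ outside a compact set. Then $u$ tends to $\infty$ at infinity, and $\int|\nabla u|^Q<\infty$.

\begin{lemma}\label{lift}
There is $H<\infty$ such that, for every word $w$, the point $p\cdot w$ is defined for $m$-almost every $p$, and
\[
\big\|u(p\cdot w)-u(p)\big\|_{L^Q(m)}\leq H\len w .
\]
\end{lemma}

\begin{proof}
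Let $U$ be an open subset of a small ball on which $f$ is injective, and let $g=(f|_U)^{-1}$. Let $W$ be a smooth horizontal field with compact support in $f(U)$. Apply [\ref{flux}.1] to a function $\chi\in C_c^\infty(U)$ that agrees with $u$ near $g(\spt W)$. With H\"older's inequality we get
\[
\Big|\int(u\circ g)\dv W\Big|\leq C\|W\|_{L^{Q'}}\Big(K^{Q-1}\int_U|\nabla u|^Q\Big)^{1/Q}.
\]
By duality, $u\circ g$ has a horizontal gradient in $L^Q(f(U))$. The functions $|\nabla(u\circ g)|\circ f$ agree on overlaps and define a Borel function $h$ on the source. It satisfies $\int_Uh^Qdm\leq CK^{Q-1}\int_U|\nabla u|^Q$ for all such $U$. By outer regularity the same holds for Borel sets. Hence $H=\|h\|_{L^Q(m)}$ is finite.

Let $Y\in V_1$, and let $[0,T(p))$ be the maximal interval on which $p\cdot(tY)$ is defined. Each $u\circ g$ is a continuous Sobolev function, so it is absolutely continuous on almost every segment of an integral line of $Y$. Countably many sets $U$ cover the source, and the lifted flow preserves $m$. So for almost every $p$ the function $t\mapsto u(p\cdot(tY))$ is locally absolutely continuous on $[0,T(p))$, with derivative at most $|Y|\,h(p\cdot(tY))$ in modulus. By H\"older's inequality and the invariance of $m$,
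\[
\int\Big(\int_0^{\min(1,T(p))}h(p\cdot(tY))\,dt\Big)^Qdm(p)\leq H^Q .
\]
Thus, for almost every $p$, the function $u$ is bounded along the lift up to time $\min(1,T(p))$, and this part of the lift stays in a compact set. A partial lift under a local homeomorphism can be continued if it stays in a compact set. Hence $T(p)>1$ almost everywhere, and the lemma holds for words with one letter. The general case follows from the triangle inequality and the invariance of $m$.
\end{proof}

\subsection{The group law}
For a closed word $w$, let $F_w$ be the set of points $p$ for which $p\cdot w$ is defined and different from $p$. It is an open set. We want to show that it is empty.

\begin{lemma}\label{grid}
There is $C_1=C_1(\G)$ with the following property. Let $w$ be a closed word with $\len w\leq L$, and let $\lambda\geq1$ be an integer. There are $\lambda^{s+1}$ pairs of words $(c_\nu,w_\nu)$, with $w_\nu$ closed, $\len w_\nu\leq C_1L/\lambda$ and $\len c_\nu\leq L$, such that for almost every $p\in F_w$ one has $p\cdot c_\nu\in F_{w_\nu}$ for some $\nu$.
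\end{lemma}

\begin{proof}
Splitting letters if necessary, write $w$ as a concatenation of words $a_1,\dots,a_\lambda$ of length at most $L/\lambda$. Put $z_j=[a_1\cdots a_j]$, so that $z_0=z_\lambda=e$. For $0\leq i\leq\lambda^s$ let $t_i=i\lambda^{-s}$, and let $a_{ij}$ be $a_j$ with all letters multiplied by $t_i$. Then $[a_{i1}\cdots a_{ij}]=\delta_{t_i}z_j$.

On compact sets, $d$ is bounded by a multiple of the power $1/s$ of a Riemannian distance. By homogeneity it follows that
\[
d(\delta_{t_i}z_j,\delta_{t_{i+1}}z_j)\leq CL\,|t_{i+1}-t_i|^{1/s}=CL/\lambda .
\]
By \eqref{FS} there are words $r_{ij}$ of length at most $CL/\lambda$ with value $(\delta_{t_i}z_j)^{-1}\delta_{t_{i+1}}z_j$. We take $r_{i0}$ and $r_{i\lambda}$ empty. For $0\leq i<\lambda^s$ and $1\leq j\leq\lambda$ put
\[
c_{ij}=a_{i1}\cdots a_{i,j-1},\qquad w_{ij}=r_{i,j-1}\,a_{i+1,j}\,r_{ij}^{-1}\,a_{ij}^{-1}.
\]
The words $w_{ij}$ are closed, and the bounds on the lengths hold.

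By Lemma~\ref{lift}, all the lifts below exist for almost every $p$. Put $p_{ij}=p\cdot(a_{i1}\cdots a_{ij})$. Suppose that $p\cdot c_{ij}=p_{i,j-1}$ lies outside $F_{w_{ij}}$ for all $i$ and $j$. This means that
\[
p_{i,j-1}\cdot(r_{i,j-1}\,a_{i+1,j})=p_{ij}\cdot r_{ij}.
\]
Induction on $j$ gives $p_{ij}\cdot r_{ij}=p_{i+1,j}$. For $j=\lambda$ this reads $p_{i\lambda}=p_{i+1,\lambda}$. Since $t_0=0$, we get $p\cdot w=p_{0\lambda}=p$. So $p\notin F_w$.
\end{proof}

\begin{lemma}\label{law}
The set $F_w$ is empty for every closed word $w$.
\end{lemma}

\begin{proof}
By \eqref{Qs} we can fix $\lambda$ so large that $\vartheta=C_1/\lambda$ and $N=\lambda^{s+1}$ satisfy $N^{1/Q}\vartheta<1$. Let $L=\len w$. Apply Lemma~\ref{grid} to $w$, then to each $w_\nu$, and so on. We obtain a rooted tree with $N^k$ vertices at level $k$. A vertex $v$ at level $k\geq1$ carries a closed word $w_v$ of length at most $\vartheta^kL$ and a word $c_v$ of length at most $\vartheta^{k-1}L$.

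For almost every $p$ we may define points $p_v$ for all vertices. We put $p$ at the root, and $p_v=p_{v'}\cdot c_v$ if $v'$ is the parent of $v$. Each map $p\mapsto p_v$ is injective and preserves $m$. Let $\Delta_k(p)$ be the maximum of $|u(p_v)-u(p_{v'})|$ over the vertices $v$ at level $k$. By Lemma~\ref{lift},
\[
\|\Delta_k\|_{L^Q(m)}\leq N^{k/Q}\vartheta^{k-1}LH .
\]
These bounds are summable, so $\sum_k\Delta_k(p)<\infty$ almost everywhere. For such $p$, the function $u$ is bounded on the points $p_v$. Hence all of them lie in one compact set $S$.

There is $\rho>0$ such that for every $p'\in S$ the map $f$ has an inverse branch on $B(f(p'),\rho)$ that sends $f(p')$ to $p'$. So $S\cap F_{w'}=\emptyset$ whenever $w'$ is closed and $\len w'<\rho$. On the other hand, for almost every $p\in F_w$, Lemma~\ref{grid} provides an infinite branch of the tree along which $p_v\in F_{w_v}$. The lengths of these words $w_v$ tend to zero. Thus $m(F_w)=0$, and the open set $F_w$ is empty.
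\end{proof}

\subsection{Proof of Theorem~\ref{zorich}}
Call two points of the source equivalent if one is obtained from the other by lifting a word. By \eqref{FS} and the local invertibility of $f$, the equivalence classes are open. So there is only one class.

Suppose that $f(p)=f(p')$, and write $p'=p\cdot w$. Then $f(p')=f(p)[w]$, so $w$ is closed, and Lemma~\ref{law} gives $p'=p$. Hence $f$ is injective. It follows that $\mu(\G)=\int_{f(\G)}\psi\leq1$. By Lemma~\ref{infinite}, $f$ is surjective.\qed

\subsection{Ultrarigid groups}\label{ultraproof}
We prove Corollary~\ref{ultra}. At almost every point, either $Df=0$ or $J>0$. In the second case $Df$ is a strata preserving automorphism, hence a dilation. In both cases $|Df|^Q=J$. So $f$ is $1$-quasiregular, and by Theorem~\ref{main} it is open and discrete.

Let $\Omega'$ be the open set where $f$ is a local homeomorphism. By the theorem of Chernavskii and V\"ais\"al\"a \cite{Vai}, its complement has topological dimension at most $n-2$. So $\Omega'$ is dense and connected. Near a point of $\Omega'$ the map $f$ is a quasiregular embedding. It is Pansu differentiable almost everywhere, and $J$ is its volume derivative by Lemma~\ref{degree}. Hence it is quasiconformal in the metric sense \cite[Theorem 9.8]{HKST}.

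By the theorem of \cite{LOW}, a quasiconformal embedding of a domain of an ultrarigid group is the restriction of a dilation followed by a left translation. Two maps of this form that agree on an open set are equal. Therefore a single one agrees with $f$ on $\Omega'$, and by continuity on $\Omega$.\qed

\section{Horizontal fields with prescribed divergence}\label{proofflux}

\subsection{Two constructions}
Let $E_1,\dots,E_n$ be a basis of left invariant vector fields, with $E_j\in V_{w_j}$. These fields preserve Haar measure, so the divergence of $\sum U_jE_j$ is $\sum E_jU_j$. Since $V_1$ generates $\g$, we can write $E_j=\sum_iX_iP_{ij}$, where $P_{ij}$ is a linear combination of products of $w_j-1$ horizontal fields. Hence the horizontal field $W$ with components
\begin{equation}\label{convert}
W_i=\sum_jP_{ij}U_j
\end{equation}
has the same divergence as $\sum U_jE_j$, and no larger support.

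\begin{lemma}\label{compact}
If $\phi\in C_c^\infty(\G)$ and $\int\phi=0$, then $\phi=\dv W$ for a smooth horizontal field $W$ with compact support.
\end{lemma}

\begin{proof}
The form $\phi\,\vol$ has a compactly supported primitive. So $\phi$ is the divergence of a compactly supported vector field, to which we apply \eqref{convert}.
\end{proof}

\begin{lemma}\label{radial}
Let $y\in\G$, and let $b\in C^\infty(\R)$ vanish near $+\infty$. There is a smooth horizontal field $W^b$ on $\G$, vanishing near $y$, such that
\[
\dv W^b=b'(\ell_y)\,e^{Q\ell_y},\qquad|W^b|\leq C\,b^*(\ell_y)\,e^{(Q-1)\ell_y}.
\]
\end{lemma}

\begin{proof}
By left invariance we may assume $y=e$, and we write $\ell=\ell_e$. Let $\mathcal E$ be the generator of the dilations. It has divergence $Q$, and $\mathcal E\ell=-1$. So $e^{Q\ell}\mathcal E$ is divergence free on $\G\setminus\{e\}$, and the field $U=-b(\ell)e^{Q\ell}\mathcal E$ has divergence $b'(\ell)e^{Q\ell}$.

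Since $\mathcal E$ is dilation invariant, $\mathcal E=\sum c_jE_j$ with $c_j$ homogeneous of degree $w_j$. Thus $U_j=b(\ell)h_j$, where $h_j$ is smooth on $\G\setminus\{e\}$ and homogeneous of degree $w_j-Q$. The functions $X_i\ell$ are homogeneous of degree $-1$. By the Leibniz rule, $P_{ij}U_j$ is a sum of terms $b^{(k)}(\ell)h$, where $k\leq w_j-1\leq s-1$ and $h$ is independent of $b$ and homogeneous of degree $1-Q$. So the field \eqref{convert} has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{flux}}
We begin with [\ref{flux}.1]. Only the values of $W$ near the compact set $f(\spt\chi)$ matter, so we may assume that $W$ has compact support. The form $\omega=\iota_W\vol$ has weight $Q-1$, and $d\omega=(\dv W)\vol$. By Stokes' theorem,
\[
\int\chi\,f_\rho^*d\omega=-\int d\chi\wedge f_\rho^*\omega .
\]
The form $d\chi$ has weight at least $1$. So Theorem~\ref{kmx} applies to both sides, and gives
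\[
\int\chi\,(\dv W)(f)\,J=-\int d\chi\wedge f_P^*\omega .
\]
The norm of $Df$ on $V_j$ is at most $C|Df|^j$. Hence $f_P^*\omega$, which has weight $Q-1$, has norm at most $C|W(f)|\,|Df|^{Q-1}$. Nonzero forms of top degree have weight $Q$, so only the horizontal part of $d\chi$ contributes. This proves [\ref{flux}.1].

Take now $\chi=\eta^Q$. Using $|Df|^{Q-1}\leq(KJ)^{1/Q'}$ and H\"older's inequality, we obtain
\begin{multline}\label{holder}
\Big|\int\eta^Q(\dv W)(f)\,J\Big|\\
\leq C\Big(\int\eta^Q|W(f)|^{Q'}J\Big)^{1/Q'}\Big(\int_{\{W(f)\neq0\}}K^{Q-1}|\nabla\eta|^Q\Big)^{1/Q}.
\end{multline}
For smooth $b$, the inequality [\ref{flux}.2] is \eqref{holder} for $W=W^b$, because $(Q-1)Q'=Q$. The case $b\in C^s$ follows by mollification.

It remains to define $\psi$ and to prove [\ref{flux}.3]. Choose a smooth $b$ equal to $e^{Qt}$ for $t\leq0$ and to $0$ for $t\geq1$. Let $W^b$ be the field of Lemma~\ref{radial} for $y=e$. Where $\|z\|\geq1$ we have
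\[
\dv W^b(z)=Q\|z\|^{-2Q},\qquad|W^b(z)|\leq C\|z\|^{1-2Q}.
\]
Testing against dilated cutoff functions shows that $\int\dv W^b=0$. Let $\psi$ be a smooth positive function with $\int\psi=1$ that equals $a\dv W^b$ on $\{\|z\|\geq1\}$, for some $a>0$.

Given $\phi\in C_c^\infty(\G)$, put $\beta=\int\phi$. The function $\phi-\beta\psi+\beta a\dv W^b$ has compact support and integral zero. By Lemma~\ref{compact}, we get $\phi-\beta\psi=\dv W$, where $W$ agrees with $-\beta aW^b$ outside a compact set. Since $(2Q-1)Q'\geq2Q$, the function $|W|^{Q'}$ is bounded by a multiple of $\psi$ that depends on $\phi$. Now [\ref{flux}.3] follows from \eqref{holder}.\qed

\end{document}
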